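\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{coroll}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{An exact Ihara constant for towers with one branch point}
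\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q=p^{2m+1}$ with $p\ge 7$ and $m\ge 1$. We consider the pro-$p$ extensions of $\F_q(x)$ that are unramified outside $\infty$ and in which all finite rational places split. We determine the least bound on the ramification at $\infty$ that allows such an extension to be infinite. This gives the exact value of Ihara's constant for the corresponding class of towers. For square $q$ the same class attains the Drinfeld--Vl\u adu\c t bound. Over large prime fields we locate the threshold to within $56/(p-1)$ and show that it does not follow the same formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the theorem}

Let $q=p^n$ be a prime power and let $K=\F_q(x)$. Let $\Omega$ be the maximal Galois pro-$p$ extension of $K$ that is unramified outside $\infty$ and in which the places $x=a$ ($a\in\F_q$) split completely. An everywhere unramified extension of $K$ with a split rational place is trivial. Hence an inertia group at $\infty$ surjects onto the Frattini quotient of $\Gal(\Omega/K)$, and $\Omega/K$ is totally ramified at $\infty$.

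The \emph{break} of a non-trivial finite Galois subextension is the last jump of its ramification filtration at $\infty$ in the upper numbering. For $u\ge 0$ let $K_u$ be the compositum of the finite Galois subextensions of break at most $u$. For a finite subextension $E$, not necessarily Galois, let $g(E)$ be its genus and $N(E)=q[E:K]+1$ its number of rational places.

\begin{df}
A \emph{tower in $\Omega$} is an infinite, strictly increasing sequence $(E_i)$ of finite subextensions of $\Omega/K$. Its \emph{limit} is $\lim N(E_i)/g(E_i)$. Let $A_1(q)$ be the supremum of the limits of all towers in $\Omega$, and let
\[ u(q)=\inf\{u : [K_u:K]=\infty\}. \]
\end{df}

\begin{thm}\label{thm:main}
Suppose that $q=p^{2m+1}$ with $p\ge 7$ and $m\ge 1$. Then $K_u/K$ is infinite if and only if
\[ u\ \ge\ p^{m+1}+4+\frac{2p^{m+1}+4}{q-1}. \]
\end{thm}

The genus formula gives $A_1(q)=2q/(u(q)-1)$ (Lemma~\ref{lm:genus}), so we obtain the following.

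\begin{coroll}\label{cor:main}
Under the same hypotheses,
\[ A_1(q)=\frac{2q(q-1)}{p^{m+1}(q+1)+3q+1}, \]
and this value is the limit of a tower in $\Omega$.
\end{coroll}

The field $K_{u(q)}$ is infinite because it contains an explicit extension whose Galois group is open in a unitary group in three variables over a local function field. The main content of the theorem is that every smaller $K_u$ is finite. The difficulty is that the nilpotency class of $\Gal(K_u/K)$ tends to infinity as $u$ approaches $u(q)$, whereas Lie theory describes only the quotients of class less than $p$. We use it in class six, where we find the Serre relations of type $A_2^{(2)}$. These relations bound the growth of the whole lower central series, and the bound leaves no room for a second infinite quotient beside the unitary one.

\subsection{Comparison with the square case}

Ihara's constant $A(q)$ is the upper limit of $N(E)/g(E)$ over all function fields $E/\F_q$, as $g(E)\to\infty$. One has $A(q)\le\sqrt q-1$ \cite{DV}, with equality if $q$ is a square \cite{Ih}, \cite{GS}. Clearly $A_1(q)\le A(q)$. For squares nothing is lost by restricting to towers in $\Omega$.

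\begin{prop}\label{prop:square}
If $q$ is a square, then $A_1(q)=\sqrt q-1$.
\end{prop}

By contrast, the value in Corollary~\ref{cor:main} is less than $2p^m=2\sqrt{q/p}$.

\subsection{Comparison with Ihara's constant}

The value of $A(q)$ is not known for any non-square $q$, and we do not determine it. Our upper bound applies only to towers in $\Omega$. We also prove nothing about odd powers of $2$, $3$ or $5$.

For $q=p^{2m+1}$ with $m\ge 1$, Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} proved that
\[ A(q)\ge 2\Big(\frac1{p^m-1}+\frac1{p^{m+1}-1}\Big)^{-1}. \]
The case $m=1$ is due to Zink \cite{Zi}. The value of $A_1(q)$ in Corollary~\ref{cor:main} is larger than this bound, since $2/A_1(q)<p^{-m}+4/q$.

\subsection{The prime case}

Setting $m=0$ in Theorem~\ref{thm:main} would give the threshold $p+6+6/(p-1)$. For large $p$ this is the wrong value.

\begin{thm}\label{thm:prime}
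Suppose that $q=p$.
\begin{enumerate}
\item If $p\ge 13$ and $u<p+4$, then $[K_u:K]\le p^5$.
\item If $p\ge 59$ and $u\ge p+4+56/(p-1)$, then $K_u/K$ is infinite.
\end{enumerate}
In particular $A_1(p)=2-6/p+O(p^{-2})$.
\end{thm}

Here the infinite extension comes from a Golod--Shafarevich algebra on two generators.

\subsection{Example: $q=7^3$}

The field $K_u$ is infinite precisely when $u\ge 53+\frac{17}{57}$, and $A_1(343)=39102/2981=13.11\ldots$. Zink's bound is $10.66\ldots$ and the Drinfeld--Vl\u adu\c t bound is $17.52\ldots$.

\subsection{Previous work}

The abelian subextensions of $\Omega/K$ are ray class fields, and they were studied by Lauter \cite{La} and Auer \cite{Au}. Lauter showed that for $q=p^{2m+1}$ the first non-trivial one has break $p^{m+1}+1$, and she described the Hermitian, Suzuki and Ree curves in these terms. Theorem~\ref{thm:main} shows that for $p\ge7$ and $m\ge 1$ the extension becomes infinite a little more than three units later.

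Extensions with wild ramification of bounded depth were studied by Hajir and Maire \cite{HM}, and applied to $A(2)$ and $A(3)$ by Duursma and Mak \cite{DM}, following Kuhnt. Those papers give sufficient conditions for infinitude. Good recursive towers over prime fields were found by Bassa and Ritzenthaler \cite{BR}.

Several of our tools are adapted from elsewhere. Measuring ramification by the radius of a disc over which a cover splits is the point of view of Abbes and Saito \cite{AS}. The iterated brackets in Lemma~\ref{lm:cost} appear, for groups of class less than $p$, in Abrashkin's description of the ramification filtration \cite{Ab}. We prove the versions that we need. The equation defining the unitary extension is that of a level structure on a shtuka, in the spirit of the Drinfeld modular towers of \cite{BBGS}. The descent in Lemma~\ref{lm:serre} is the usual Weyl group argument for Kac--Moody algebras \cite[Ch.~5]{Kac}.

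\subsection{Organisation of the paper}

Section~\ref{sec:proofs} proves the results above, assuming one lemma on ramification and two on graded Lie algebras. These three lemmas are proved in Section~\ref{sec:tech}.

\section{Proofs}\label{sec:proofs}

\subsection{The threshold for $m\ge1$}

\begin{lm}\label{lm:genus}
Every tower in $\Omega$ has limit at most $2q/(u(q)-1)$. Every tower contained in $K_u$ has limit at least $2q/(u-1)$.
\end{lm}

\begin{proof}
Let $\Omega^v$ be the fixed field of the $v$-th upper ramification group. The Hurwitz formula and the conductor--discriminant formula \cite[Ch.~VI]{Se} give
\[ \frac{2g(E)-2}{[E:K]}=-2+\int_{-1}^\infty\Big(1-\frac{[E\cap\Omega^v:K]}{[E:K]}\Big)\,dv . \]
If $v<u(q)$, then $\Omega^v/K$ is finite, so the integrand tends to $1$ along any tower. If $E\subset K_u$, the integrand vanishes for $v>u$.
\end{proof}

It is convenient to work over $F=\F_q(z)$, where $z=x^q-x$. The extension $K/F$ is Galois with group $\F_q$, and its only ramification jump is $1$. The conditions defining $\Omega$ are invariant under translation of $x$. Thus $\Omega$ is also the maximal Galois pro-$p$ extension of $F$ that is unramified outside $\infty$ and split at $z=0$.

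Let $\GG=\Gal(\Omega/F)$. For $S\ge0$ let $G(S)$ be the largest quotient of $\GG$ all of whose non-trivial finite quotients have break at most $1+S$. The Herbrand function of $K/F$ satisfies $\psi(1+S)=1+qS$, so
\begin{equation}\label{eq:herbrand}
G(S)=\Gal(K_{1+qS}/F).
\end{equation}
We write $\gamma_d$ for the terms of the lower central series.

\begin{lm}\label{lm:class6}
Suppose that $p\ge7$ and $0\le S<2$. Put $c=n\lfloor 1+S\rfloor$.
\begin{enumerate}
\item The abelianisation of $G(S)$ is $\F_p^c$.
\item Let $\ff$ be the free nilpotent Lie algebra of class $6$ over $\F_p$ on $c$ generators. Any surjection $G(S)\to\exp\ff$ induces an isomorphism $G(S)/\gamma_7\cong\exp\ff$.
\end{enumerate}
\end{lm}

Here $\exp$ denotes Lazard's equivalence between finite Lie rings of $p$-power order and finite $p$-groups, both of class less than $p$ \cite{Lz}. It preserves the lower central series and the associated graded Lie ring.

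\begin{proof}
(1) By Artin--Schreier theory the homomorphisms $\GG\to\F_p$ correspond to the polynomials $\sum_{p\nmid a}c_az^a$ over $\F_q$, and the break is the degree. A cyclic quotient of order $p^2$ has break at least $p$. This follows from local class field theory, as the $p$-th power of a principal unit is a unit of level at least $p$.

(2) By (1) the group $G(S)/\gamma_7$ is finite and generated by $c$ elements. Let $\tilde\ff$ be the free nilpotent Lie algebra of class $6$ over $\Z_p$ on $c$ generators. Lifting the generators of $\ff$, we can write the Lie ring of $G(S)/\gamma_7$ as $\tilde\ff/p\mathfrak a$ for an ideal $\mathfrak a$. By (1), $\mathfrak a$ surjects onto the abelianisation of $\tilde\ff$. Hence $\mathfrak a=\tilde\ff$.
\end{proof}

We construct quotients of $\GG$ from Lang's equation. Let $\ell$ be $p$ or $q$. Let $R$ be a finite $\F_\ell$-algebra with a nilpotent two-sided ideal $\fm$, and let $\sigma$ act on $R\otimes\Omega$ by the $\ell$-th power map of $\Omega$. (Tensor products with $R$ are over $\F_\ell$.) For $\Phi\in1+\fm\otimes z\F_q[z]$ the equation
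\begin{equation}\label{eq:lang}
\sigma Y=Y\Phi
\end{equation}
defines an \'etale $(1+\fm)$-torsor over the affine line which is trivial at $z=0$. Fix a place of $\Omega$ above $x=0$. There is a unique solution $Y\in1+\fm\otimes\Omega$ with value $1$ at that place, and $\rho(\tau)=Y\tau(Y)^{-1}$ defines a homomorphism $\rho:\GG\to1+\fm$. If $\Phi$ takes values in a connected algebraic subgroup defined over $\F_\ell$, then so do $Y$ and $\rho$.

Let $\theta:\Omega\to\Omega[[\eps]]$ be the Taylor expansion, that is, the $\F_q$-algebra homomorphism with $\theta(z)=z+\eps$ that is the identity modulo $\eps$. Put
\[ H=Y^{-1}\theta(Y)=\sum_j H_j\eps^j,\qquad \Phi_i=\Phi\cdot\sigma\Phi\cdots\sigma^{i-1}\Phi. \]
We have $\sigma^iY=Y\Phi_i$, and $\theta(\sigma^iY)\equiv\sigma^iY$ modulo $\eps^{\ell^i}$. Therefore $H\equiv\Phi_i\,\theta(\Phi_i)^{-1}$ modulo $\eps^{\ell^i}$. In particular $H_j\in R\otimes\F_q[z]$.

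Suppose that the infinite word $\Phi\cdot\sigma\Phi\cdots$ is written as $\Psi_0\Psi_1\cdots$, possibly after factoring each $\sigma^i\Phi$. Put $P_i=\Psi_0\cdots\Psi_{i-1}$. Telescoping gives
\begin{equation}\label{eq:product}
H=\cdots U_2U_1U_0,\qquad U_i=P_i\,\Psi_i\,\theta(\Psi_i)^{-1}P_i^{-1}.
\end{equation}
In all our applications $U_i\to1$ in the $\eps$-adic topology.

\begin{lm}\label{lm:slope}
For $S\ge0$, the homomorphism $\rho$ factors through $G(S)$ if and only if $\limsup_j(\deg_zH_j)/j\le S$.
\end{lm}

The proof is in Section~\ref{sec:tech}. We now make this criterion explicit for products of exponentials. Suppose that $p\ge7$ and that $\Psi_i=\exp(z^{s_i}X_i)$, where
\begin{itemize}
\item $s_0<s_1<\cdots$ are powers of $p$;
\item $X_i\in\fm\otimes\F_q$ satisfies $X_i^a(R\otimes\F_q)X_i^b=0$ whenever $a+b\ge7$;
\item for some $k\ge1$ we have $X_{i+k}=X_i$ and $s_{i+k}=qs_i$ for all $i$.
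\end{itemize}
The exponential is truncated after degree $6$. Extend both sequences to $i\in\Z$ by the last condition. For integers $0\le j_t\le6$ we say that the bracket
\begin{equation}\label{eq:bracket}
(\ad X_{i-h})^{j_h}\cdots(\ad X_{i-2})^{j_2}(\ad X_{i-1})^{j_1}X_i
\end{equation}
has \emph{cost} $\sum_t j_ts_{i-t}/s_i$.

\begin{lm}\label{lm:cost}
In this situation $\rho$ factors through $G(S)$ if and only if every bracket of cost greater than $S$ vanishes.
\end{lm}

\begin{proof}
Since $s_i$ is a power of $p$, we have $U_i=\exp(-\eps^{s_i}C_i)$ with $C_i=P_iX_iP_i^{-1}$. The polynomial $C_i$ is the sum of the brackets \eqref{eq:bracket} with $h=i$, each multiplied by $z^{\sum j_ts_{i-t}}/\prod j_t!$. The exponents of $z$ are distinct, because $j_t<p$.

If all brackets of cost greater than $S$ vanish, then $\deg C_i\le Ss_i$ for all $i$. By \eqref{eq:product} we get $\deg H_j\le Sj$ for all $j$.

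Conversely, $U_{i-1}\cdots U_0$ has degree at most $6(s_0+\dots+s_{i-1})<s_i$ in $\eps$, so $H_{s_i}=-C_i$. By periodicity a non-zero bracket of cost $S'$ occurs in $C_i$ for infinitely many $i$. Hence $\limsup(\deg H_j)/j\ge S'$. Both implications now follow from Lemma~\ref{lm:slope}.
\end{proof}

For the rest of this subsection we assume that $p\ge7$ and $n=2m+1\ge3$.

Grade $M_3(\F_q[T])$ by $\deg T^bE_{ij}=3b+j-i$. Let $*$ be the $\F_q$-linear anti-involution given by $T^*=-T$ and $E_{ij}^*=(-1)^{i+j}E_{4-j,4-i}$. Let $\ft$ be the graded Lie algebra spanned by the homogeneous $X$ of positive degree with trace zero and $X^*=-X$. Its degree one part has the basis
\[ e=E_{12}+E_{23},\qquad f=TE_{31}. \]
A direct calculation gives
\begin{equation}\label{eq:ef}
(\ad e)^4E_{31}=6E_{13},\qquad(\ad f)^2E_{13}=-2T^2E_{31}.
\end{equation}
The next two lemmas are proved in Section~\ref{sec:tech}.

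\begin{lm}\label{lm:loop}
The Lie algebra $\ft$ is generated by $e$ and $f$, and $\dim\ft_{\le d}=4d/3+O(1)$. Every non-zero graded ideal of $\ft$ has finite codimension, and the centraliser of $\ft_{\ge2}$ in $\ft$ is zero.
\end{lm}

\begin{lm}\label{lm:growth}
Let $L$ be a graded Lie algebra over $\F_q$, generated by elements $D_j$ \textup($j\in\Z/n$\textup) of degree one, with a semilinear automorphism sending $D_j$ to $D_{j+1}$. Put $Z_j=[D_{j-m},D_j]$ and suppose that
\begin{enumerate}
\item[(a)] $[D_i,D_j]=0$ unless $i-j=\pm m$,
\item[(b)] $[D_i,Z_j]=0$ unless $i=j$,
\item[(c)] $(\ad D_j)^4Z_j=0$.
\end{enumerate}
Then $\dim L_{\le d}\le 5nd/3+O(1)$. If $L$ is infinite-dimensional, then also $\dim L_{\le d}\ge 4md/3+O(1)$.
\end{lm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 0.} Put $r=p^m$ and $s=p^{m+1}$, so that $q=rs$. Let
\[ S^*=\frac1r+\frac3q+\frac{2s+4}{q(q-1)}. \]
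By \eqref{eq:herbrand} we have to show that $G(S)$ is infinite if and only if $S\ge S^*$. We will use the inequalities
\begin{equation}\label{eq:size}
\frac1r<S^*<\frac1r+\frac4q<\frac2r\le\frac2p .
\end{equation}

\emph{Step 1. We construct a representation that factors through $G(S^*)$ and through no smaller $G(S)$.}
Let $\MM_d\subset M_3(\F_q[[T]])$ be the closed span of the elements of degree at least $d$. We apply \eqref{eq:lang} with $\ell=q$, $R=\MM_0/\MM_d$, $\fm=\MM_1/\MM_d$ and
\[ \Phi=\exp(zf)\exp(z^re). \]
Letting $d\to\infty$, we obtain $Y\in\GL_3(\Omega[[T]])$ and $\rho:\GG\to1+\MM_1$. The sequence $(X_i)$ is $f,e,f,e,\dots$, and $(s_i)$ is $1,r,q,rq,\dots$.

A product of $a$ factors $e$ and $b$ factors $f$ is supported on the diagonal $j-i=a-2b$. So it vanishes unless $|a-2b|\le2$. Consider a non-zero bracket \eqref{eq:bracket} with $X_i=e$. By induction, after $2t-1$ steps it contains at most $2t-1$ letters $f$, and after $2t$ steps at most $4t$ letters $e$. Thus the partial sums of $j_1,j_3,\dots$ and of $j_2,j_4,\dots$ are bounded by the corresponding partial sums for the sequence
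\begin{equation}\label{eq:extremal}
(1,3,2,4,2,4,\dots).
\end{equation}
The weights $s_{i-t}/s_i$ decrease with $t$, so by Abel summation the cost is at most
\[ \frac1r+\frac3q+\sum_{t\ge1}\Big(\frac2{rq^t}+\frac4{q^{t+1}}\Big)=S^*. \]
If $X_i=f$, the same argument applies with the sequence $(4,2,4,2,\dots)$. It bounds the cost by $(4r+2)/(q-1)$, which is at most $1/r$ as $p\ge7$.

By Lemma~\ref{lm:cost}, $\rho$ factors through $G(S^*)$. On the other hand, \eqref{eq:ef} shows that every initial segment of \eqref{eq:extremal} gives a non-zero bracket. The costs of these brackets tend to $S^*$, and each of them is non-zero in $R$ for large $d$. So $\rho$ does not factor through $G(S)$ for any $S<S^*$.

\emph{Step 2. We study the image $\Gamma$ of $\rho$.}
As $\Phi\Phi^*=1$ and $\det\Phi=1$, both $YY^*$ and $\det Y$ are fixed by $\sigma$. By the normalisation of $Y$ they equal $1$. So the elements $\gamma$ of $\Gamma$ satisfy $\gamma\gamma^*=1$ and $\det\gamma=1$. Put $\Gamma_d=\Gamma\cap(1+\MM_d)$. Then $\gr\Gamma=\bigoplus\Gamma_d/\Gamma_{d+1}$ is a Lie subalgebra of $\ft$ over $\F_p$.

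Since $Y\equiv1+xf+x^re$ in degree at most one, we have
\[ \gr_1\Gamma=\{cf+c^re: c\in\F_q\}. \]
This set spans $\ft_1$ over $\F_q$. Taking brackets, $\gr_2\Gamma$ contains $(cw^r-c^rw)[f,e]$ for all $c,w\in\F_q$. These scalars span $\F_q$ over $\F_p$. Indeed, if $\Tr_{\F_q/\F_p}(a(cw^r-c^rw))=0$ for all $c$ and $w$, then $a^rw^{r^2}=aw$ for all $w$, and so $a=0$ because $1<r^2<q$. Hence $\gr_2\Gamma=\ft_2$. By induction $\gr_d\Gamma=\ft_d$ for all $d\ge2$, since $[\gr_1\Gamma,\ft_d]$ spans $[\ft_1,\ft_d]$ over $\F_p$. By Lemma~\ref{lm:loop},
\begin{equation}\label{eq:gamma}
\log_p[\Gamma:\Gamma_d]=4nd/3+O(1).
\end{equation}
In particular $G(S^*)$ is infinite.

We claim that every non-trivial closed normal subgroup $\Delta$ of $\Gamma$ is open. By Lemma~\ref{lm:loop}, the additive span of $[\ft_{\ge2},\gr\Delta]$ is non-zero. It is a graded $\F_q$-subspace contained in $\gr\Delta$, and it is stable under $\gr_1\Gamma$. So it is an ideal of $\ft$ and has finite codimension. Thus $\Delta\supset\Gamma_d$ for large $d$.

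\emph{Step 3. We describe $G(S)/\gamma_7$ for $S\le S^*$.}
Let $\ff$ be the free nilpotent Lie algebra of class $6$ over $\F_p$ on $\xi_1,\dots,\xi_n$, and let $\beta_1,\dots,\beta_n$ be a basis of $\F_q$ over $\F_p$. For a quotient $\fl$ of $\ff$, let $R_\fl$ be the enveloping algebra of $\fl$ modulo the seventh power of its augmentation ideal. It contains $\fl$, by the Poincar\'e--Birkhoff--Witt theorem. We apply \eqref{eq:lang} with $\ell=p$, $R=R_\fl$ and
\[ \Phi=\exp(zD_0),\qquad\text{where } D_j=\sum_i\xi_i\otimes\beta_i^{p^j}\quad(j\in\Z/n). \]
This gives homomorphisms $\rho_\fl:\GG\to\exp\fl$, compatible with passage to quotients. They are surjective, because the equations $y^p-y=\beta_iz$ are independent. Here $X_i=D_i$ and $s_i=p^i$.

A non-zero bracket has $\sum j_t\le5$, hence cost at most $5/p$. By Lemma~\ref{lm:cost}, $\rho_\ff$ factors through $G(5/p)$. By Lemma~\ref{lm:class6} it identifies $G(5/p)/\gamma_7$ with $\exp\ff$. As $S\le S^*<5/p$, the map $\GG\to G(S)/\gamma_7$ is $\rho_\fl$ for some quotient $\fl$ of $\ff$.

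\emph{Step 4. We find relations.}
Keep $S\le S^*$ and $\fl$ as in Step~3. By Lemma~\ref{lm:cost} and \eqref{eq:size}, the following brackets vanish in $\fl\otimes\F_q$, where $Z_0=[D_{-m},D_0]$.
\[
\begin{array}{lll}
\text{bracket}&\text{range}&\text{cost}\\[2pt]
{[D_{-i},D_0]}&1\le i<m&p^{-i}\\
{[D_{-i},Z_0]}&m\le i\le 2m&1/r+p^{-i}\\
(\ad D_{-n})^4Z_0&&1/r+4/q
\end{array}
\]
So do their images under $\sigma$. The first line gives relation (a) of Lemma~\ref{lm:growth}. For $1\le i<m$ the element $D_{-i}$ therefore commutes with $D_0$ and $D_{-m}$, hence with $Z_0$. Together with the second line this gives (b). The third line is (c).

Let
\[ L(S)=\bigoplus_d\big(\gamma_dG(S)/\gamma_{d+1}G(S)\big)\otimes_{\F_p}\F_q. \]
The quotients are killed by $p$, by Lemma~\ref{lm:class6}(1). This Lie algebra is generated by the images of the $D_j$. The relations above are homogeneous of degree at most $6$, so they hold in $L(S)$. Thus Lemma~\ref{lm:growth} applies to $L(S)$.

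\emph{Step 5. We show that $G(S)$ is finite for $S<S^*$.}
Let $G=G(S^*)$ and let $M$ be the kernel of $G\to G(S)$. By Step~1 we have $\rho(M)\ne1$, so $\rho(M)$ is open in $\Gamma$ by Step~2. As $\rho(\gamma_dG)\subset\Gamma_d$, equation \eqref{eq:gamma} gives
\[ \log_p[M\gamma_dG:\gamma_dG]\ge4nd/3+O(1). \]
Lemma~\ref{lm:growth}, applied to $L(S^*)$, gives $\log_p[G:\gamma_dG]\le5nd/3+O(1)$. Subtracting, we find
\[ \dim L(S)_{<d}=\log_p[G:M\gamma_dG]\le nd/3+O(1). \]
Since $n=2m+1<4m$, the last part of Lemma~\ref{lm:growth} shows that $L(S)$ is finite-dimensional. Hence the pro-$p$ group $G(S)$ is finite.
\end{proof}

Corollary~\ref{cor:main} follows from the theorem and Lemma~\ref{lm:genus}.

\subsection{The square case}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Let $q=r^2$, with $p$ arbitrary. We proceed as in Step~1, using $2\times2$ matrices and
\[ \Phi=(1+zTE_{21})(1+z^rE_{12}). \]
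Then $\Psi_i=1+z^{r^i}X_i$ with $X_i^2=0$, and $U_i=1-\eps^{r^i}P_iX_iP_i^{-1}$. Both $P_i$ and $P_i^{-1}$ have degree at most $r^i/(r-1)$. By \eqref{eq:product} and Lemma~\ref{lm:slope}, $\rho$ factors through $G(2/(r-1))$.

By \eqref{eq:lang}, the image of a geometric Frobenius element at $z=1$ is conjugate to $\Phi(1)$. This matrix has trace $2+T$, so it has infinite order. By \eqref{eq:herbrand} and Lemma~\ref{lm:genus} we get $A_1(q)\ge r-1$. The opposite inequality is the Drinfeld--Vl\u adu\c t bound.
\end{proof}

\subsection{The prime case}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
We take $\ell=p$ and work in quotients $R$ of the free algebra $\F_p\langle D,B\rangle$, with $\fm=(D,B)$. Give $D$ weight $1$ and $B$ weight $2$, and put $\omega=D+zB$.

\emph{Step 1. A degree estimate.}
Suppose that $\Phi(0)=1$, that $\Phi'=\omega\Phi$, and that $\Phi^{-1}$ has degree less than $p$. By Taylor's formula,
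\[ \Phi\,\theta(\Phi)^{-1}=\sum_{j<p}W_j\eps^j,\qquad W_j=\frac1{j!}\,\Phi\,(\Phi^{-1})^{(j)}. \]
Here $W_1=-\omega$, and $W_j$ is a linear combination of products of at most $j$ factors $\omega$ or $B$. Take $\Psi_i=\sigma^i\Phi$ in \eqref{eq:product}. By Lemma~\ref{lm:slope}, $\rho$ factors through $G(S)$ provided that, for all $i$,
\begin{equation}\label{eq:prime}
\deg(\Phi_iD\Phi_i^{-1})\le Sp^i,\qquad\deg(\Phi_iB\Phi_i^{-1})\le(S-1)p^i .
\end{equation}
The polynomial $Q=\Phi B\Phi^{-1}=\sum Q_jz^j$ satisfies $Q'=[\omega,Q]$. That is,
\begin{equation}\label{eq:Q}
Q_0=B,\qquad jQ_j=[D,Q_{j-1}]+[B,Q_{j-2}].
\end{equation}

\emph{Step 2. Proof of \textup{(1)}.}
Let $\ff$ be the free nilpotent Lie algebra of class $6$ on $D$ and $B$. In $R_\ff$ all weights are at most $12$. As $p\ge13$, the equation $\Phi'=\omega\Phi$ has a solution with $\Phi(0)=1$ in which the coefficient of $z^j$ has weight $j$. We have $\log\Phi\in\ff[z]$, because this holds over $\mathbb Q$ and all denominators are prime to $p$.

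Modulo commutators $\log\Phi=Dz+Bz^2/2$, so $\rho$ maps onto $\exp\ff$. Conjugation adds weight at most $10$ to $D$ or $B$, so \eqref{eq:prime} holds with $S=1+10/p<2$. By Lemma~\ref{lm:class6}, $G(1+10/p)/\gamma_7=\exp\ff$.

Now let $S<1+3/p$. Then $G(S)/\gamma_7=\exp\fl$ for a quotient $\fl$ of $\ff$, and this group is cut out by the image of $\Phi$ in $R_\fl[z]$. The product $U_{i-1}\cdots U_0$ has degree at most $12p^{i-1}<p^i$ in $\eps$. Hence
\[ H_{p^i}=-\Phi_i(D+z^{p^i}B)\Phi_i^{-1}. \]
For $j\le10$ the coefficient of $z^{p^i+jp^{i-1}}$ in this polynomial is $-Q_j$, by the uniqueness of expansions in base $p$. Lemma~\ref{lm:slope} therefore gives $Q_3=Q_4=0$ in $\fl$.

Put $Z=[D,Q_2]$ and $V=[B,Z]$. By \eqref{eq:Q},
\[ [D,B]=Q_1,\quad[D,Q_1]=2Q_2,\quad[B,Q_1]=-Z,\quad[B,Q_2]=0 . \]
Applying $\ad D$ to the last two relations gives $[D,Z]=0$ and $V=-[Q_1,Q_2]$. The two expressions for $V$ give $[D,V]=[Q_1,Z]$ and $[D,V]=-[Q_1,Z]$, so both brackets vanish. Applying $\ad D$ once more gives $[Q_2,Z]=0$, and then $[B,V]=[Z,Q_2]=0$.

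So $\fl$ is spanned by $D,B,Q_1,Q_2,Z,V$ and has class at most $5$. Thus $\gamma_6G(S)=\gamma_7G(S)$, which forces $\gamma_6G(S)=1$. It follows that $|G(S)|\le p^6$, and \eqref{eq:herbrand} gives (1).

\emph{Step 3. Proof of \textup{(2)}.}
Over the free algebra, let $\Phi$ and $\bar\Phi$ be the polynomials of degree $28$ with constant term $1$ that solve
\[ \Phi'=\omega\Phi,\qquad\bar\Phi'=-\bar\Phi\omega \]
modulo $z^{28}$. Let $Q=\sum_{j\le3}Q_jz^j$ be defined by \eqref{eq:Q}. Let $R_\infty$ be the quotient of the free algebra by the coefficients of
\[ Q'-[\omega,Q],\qquad\Phi'-\omega\Phi,\qquad\bar\Phi'+\bar\Phi\omega . \]
These are six homogeneous relations, of weights $6,7,29,30,29,30$. The Golod--Shafarevich inequality \cite{Er} says that the Hilbert series $h(t)$ of $R_\infty$ satisfies
\[ h(t)\,(1-t-t^2+t^6+t^7+2t^{29}+2t^{30})\ge1 \]
coefficientwise. At $t=3/4$ the second factor is
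\[ -\frac{17}{16384}+\frac72\Big(\frac34\Big)^{29}<-0.00103+0.00084<0 . \]
So $h$ is not a polynomial, and $R_\infty$ is infinite-dimensional.

Let $R$ be the quotient of $R_\infty$ by all weights above some $d\ge2$. The product $\bar\Phi\Phi$ has derivative zero and degree at most $56<p$, so $\bar\Phi=\Phi^{-1}$. The polynomial $Q\Phi-\Phi B$ solves $y'=\omega y$, vanishes at $0$ and has degree less than $p$, so it is zero. Thus $\Phi B\Phi^{-1}=Q$ has degree at most $3$. It follows that
\[ \deg(\Phi_iD\Phi_i^{-1})\le\frac{56p^i}{p-1},\qquad\deg(\Phi_iB\Phi_i^{-1})\le3p^{i-1}+\frac{56p^{i-1}}{p-1}. \]
So \eqref{eq:prime} holds with $S=1+3/p+56/(p(p-1))$, independently of $d$.

As in Step~2, $\rho$ surjects onto $(1+\fm)/(1+\fm^2)$. Its image therefore spans $R$, and $|G(S)|\ge\dim R$. Letting $d\to\infty$ shows that $G(S)$ is infinite, and \eqref{eq:herbrand} gives (2). The estimate for $A_1(p)$ follows from Lemma~\ref{lm:genus}.
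\end{proof}

\section{Ramification and Lie algebra arguments}\label{sec:tech}

\begin{proof}[Proof of Lemma~\ref{lm:slope}]
Let $E$ be the fixed field of $\ker\rho$. It is generated over $F$ by the coordinates of $Y$. Let $\hat E/\hat F$ be the completion of $E/F$ at $\infty$, and put $t=1/z$. The map $\theta$ extends to $\hat F=\F_q((t))$ by the substitution $t\mapsto t+\delta$, where $\delta=(z+\eps)^{-1}-z^{-1}$. It then extends uniquely to the separable extension $\hat E$.

All discs below are centred at $0$ and lie in a complete algebraically closed extension of $\hat E$. The change of variable $\eps\mapsto\delta$ identifies the disc $|\eps|<|z|^{-S}$ with the disc $|\delta|<|t|^{S+2}$. Call this disc $\mathcal D$.

The condition $\limsup(\deg H_j)/j\le S$ says that $H$ converges on $\mathcal D$, or equivalently that $\theta(Y)$ does. The elements $y\in\hat E$ such that $\theta(y)$ converges on $\mathcal D$ form an $\hat F$-subalgebra. So the condition holds if and only if $\theta(y)$ converges on $\mathcal D$ for all $y\in\hat E$. This is automatic if $E=F$. Otherwise let $v$ be the break of $E/F$. We have to show that the condition is equivalent to $v\le1+S$.

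Let $\pi$ be a uniformiser of $\hat E$, and write $t=\phi(\pi)$ with $\phi\in\F_q[[X]]$. Then $\theta(\pi)=\pi+\eta(\delta)$, where $\eta(\delta)$ is the formal inverse of the function $\eta\mapsto\phi(\pi+\eta)-t$. By Weierstrass preparation, $\phi(X)-t$ is a unit times the minimal polynomial of $\pi$. Hence for $|\eta|<1$,
\[ |\phi(\pi+\eta)-t|=\prod_{\tau\in\Gal(E/F)}|\pi+\eta-\tau\pi| . \]
Let $\varrho=\min_{\tau\ne1}|\tau\pi-\pi|$. Our function has a single simple zero in the disc $|\eta|<\varrho$. So it maps this disc isomorphically onto the open disc of radius
\[ \varrho\prod_{\tau\ne1}|\tau\pi-\pi|=|t|^{1+v}, \]
where the equality is the formula for the Herbrand function in \cite[IV, \S3, Lemma~3]{Se}. The function is not injective on any larger disc.

If $v\le1+S$, then $\eta(\delta)$ converges on $\mathcal D$. So does every $\theta(y)$, as $\hat E=\hat F[\pi]$.

Conversely, suppose that $\eta(\delta)$ converges on an open disc of radius greater than $|t|^{1+v}$. After shrinking that disc we may assume that its image lies in $|\eta|<1$. The image is a disc strictly larger than $|\eta|<\varrho$. The identity $\phi(\pi+\eta(\delta))-t=\delta$ shows that our function is injective on it. This is a contradiction.
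\end{proof}

From now on $p\ge7$ and all Lie algebras are over $\F_q$.

\begin{proof}[Proof of Lemma~\ref{lm:loop}]
Write $\mathfrak{sl}_3=\fg_0\oplus\fg_1$, where $*$ acts by $-1$ on $\fg_0$ and by $1$ on $\fg_1$. Then $\fg_0\cong\mathfrak{sl}_2$ contains $e$ as raising operator. The space $\fg_1$ is its irreducible five-dimensional module, with basis $(\ad e)^iE_{31}$ for $0\le i\le4$. Reading indices modulo $2$, we have
\[ \ft=\F_qe\oplus\bigoplus_{b\ge1}T^b\fg_b . \]
This gives the dimension count. By irreducibility $[\fg_a,\fg_b]=\fg_{a+b}$, so $e$ and $f$ generate $\ft$.

Let $\mathfrak a$ be a non-zero graded ideal. A homogeneous element of $\ft$ involves at most two powers of $T$. If it involves two, one of its terms is a multiple of $T^be$ or $T^bE_{13}$, and $\ad e$ kills that term but not the other. So $\mathfrak a$ contains a non-zero element involving only one power of $T$. Applying $\ad e$ repeatedly, we find that $\mathfrak a$ contains $T^be$ with $b$ even or $T^bE_{13}$ with $b$ odd. By \eqref{eq:ef} it then contains $T^bE_{31}$ for some odd $b$. Hence it contains $T^c\fg_c$ for all $c\ge b$.

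The centraliser of $\ft_{\ge2}$ is a graded ideal. It does not have finite codimension, because $[T^2\fg_0,T^c\fg_c]\ne0$ for all $c\ge1$. So it is zero.
\end{proof}

Let $\fs$ be the graded Lie algebra with generators $e$, $f$ of degree one and relations
\[ (\ad f)^2e=0,\qquad(\ad e)^5f=0 . \]
It surjects onto $\ft$. We do not need this map to be injective, only the following.

\begin{lm}\label{lm:serre}
We have $\dim\fs_{\le d}\le5d/3+O(1)$. The map $\fs\to\ft$ factors through every infinite-dimensional graded quotient of $\fs$.
\end{lm}

\begin{proof}
Let $\mu(a,b)$ be the dimension of the component of $\fs$ of degree $a$ in $e$ and $b$ in $f$. We first show that
\begin{equation}\label{eq:weyl}
\mu(a,b)=\mu(4b-a,b)\ \text{ for } b\ge1,\qquad\mu(a,b)=\mu(a,a-b)\ \text{ for } a\ge1 .
\end{equation}

Let $V$ be the irreducible five-dimensional representation of the algebraic group $\SL_2$. Write $f$ for a lowest weight vector and $e$ for the raising operator. Comparing presentations shows that $\fs=\F_qe\ltimes\mathfrak u$, where $\mathfrak u$ is the free Lie algebra on $V$ modulo the elements $e^i\cdot[f,e\cdot f]$ for $i\ge0$. Now $[f,e\cdot f]$ is a lowest weight vector of weight $-6$. Since $6<p$, these relations span an $\SL_2$-submodule. So $\SL_2$ acts on $\mathfrak u$, preserving the degree $b$. The component of bidegree $(a,b)$ has weight $2a-4b$. This proves the first identity.

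For the second, exchange the roles of $e$ and $f$ and take $V$ of dimension two. The relation $(\ad e)^4(f\cdot e)$ is a lowest weight vector of weight $-3$, and the component of bidegree $(a,b)$ has weight $2b-a$.

Both substitutions in \eqref{eq:weyl} preserve $|a-2b|$ and $\gcd(a,b)$. If $a,b\ge1$ and $a\ne2b$, one of them decreases $a+b$. If $a\le0$ or $b\le0$, then $\mu(a,b)=0$ except for $\mu(1,0)=\mu(0,1)=1$. So for $a\ne2b$ we have $\mu(a,b)\le1$, and $\mu(a,b)=0$ unless
\begin{equation}\label{eq:real}
|a-2b|=1,\qquad\text{or}\qquad|a-2b|=2\text{ and $b$ is odd}.
\end{equation}
Moreover $\mu(2b,b)\le\mu(2b-1,b)+\mu(2b,b-1)\le2$. Thus $\sum_a\mu(a,b)$ is at most $4$ for even $b$ and at most $6$ for odd $b$. As $a+b=3b+O(1)$, the first assertion follows.

Every bidegree with $a,b\ge0$ satisfying \eqref{eq:real} occurs in $\ft$. So the kernel $\mathfrak z$ of $\fs\to\ft$ is concentrated in the bidegrees $(2b,b)$. Being an ideal, it is therefore central.

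Let $\mathfrak a$ be a graded ideal of $\fs$ that is not contained in $\mathfrak z$. By Lemma~\ref{lm:loop} we have $\fs_d\subset\mathfrak a+\mathfrak z$ for large $d$. Then $\fs_{d+1}=[\fs_1,\fs_d]\subset\mathfrak a$, so $\fs/\mathfrak a$ is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:growth}]
Let $\fh_j$ be the subalgebra generated by $D_j$ and $D_{j-m}$, and let $\fh_j'$ be its part of degree at least two. By (b) and (c), $\fh_j$ is a graded quotient of $\fs$ under $e\mapsto D_j$, $f\mapsto D_{j-m}$.

We claim that
\begin{equation}\label{eq:commute}
[D_i,\fh_j']=0\quad\text{if } i\notin\{j,j-m\}.
\end{equation}
We may take $j=0$. The space $\fh_0'$ is obtained from $Z_0$ by applying $\ad D_0$ and $\ad D_{-m}$, and $[D_i,Z_0]=0$. So it suffices to show that $[D_i,D_0]$ and $[D_i,D_{-m}]$ centralise $\fh_0'$. By (a), the only cases to consider are $Z_m$ and $Z_{-m}$.

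By (b), $Z_m$ centralises $\fh_0$. For $Z_{-m}$, let $V\subset\fh_{-m}$ be the span of the elements $(\ad D_{-m})^aZ_{-m}$ with $a\ge0$. By (b), $D_0$ commutes with $Z_{-m}$, and $Z_0=[D_{-m},D_0]$ centralises $\fh_{-m}$. Induction on $a$ gives $[D_0,V]=0$. Thus $V$ is an $\fh_0$-module on which $D_0$ acts by zero, so $\fh_0'$ acts by zero. This proves \eqref{eq:commute}.

It follows that the span of the $D_j$ and the $\fh_j'$ is stable under every $\ad D_i$, so it equals $L$. The upper bound now follows from Lemma~\ref{lm:serre}.

Suppose that $L$ is infinite-dimensional. Then so is one $\fh_j$, and hence every $\fh_j$, because the semilinear automorphism permutes them cyclically. By Lemma~\ref{lm:serre} there are graded surjections $\fh_j\to\ft$. They kill the centre of $\fh_j$, as $\ft$ has trivial centre.

Since $m$ is prime to $n$, the pairs $\{j,j-m\}$ are the edges of a cycle of length $n=2m+1$. Choose a set $J$ of $m$ indices for which these pairs are disjoint. Suppose that $\sum_{j\in J}y_j=0$ with $y_j\in\fh_j'$. By \eqref{eq:commute} each $y_j$ is central in $\fh_j$. So $\sum_{j\in J}\fh_j'$ maps onto $\bigoplus_{j\in J}\ft_{\ge2}$, and $\dim L_d\ge m\dim\ft_d$ for all $d\ge2$. The lower bound follows from Lemma~\ref{lm:loop}.
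\end{proof}

\begin{thebibliography}{BBGS}

\bibitem[Ab]{Ab} V.~A. Abrashkin, \emph{Ramification filtration of the Galois group of a local field}, Amer. Math. Soc. Transl. Ser.~2 \textbf{166} (1995), 35--100.

\bibitem[AS]{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem[Au]{Au} R.~Auer, \emph{Ray class fields of global function fields with many rational places}, Acta Arith. \textbf{95} (2000), 97--122.

\bibitem[BBGS]{BBGS} A.~Bassa, P.~Beelen, A.~Garcia and H.~Stichtenoth, \emph{Towers of function fields over non-prime finite fields}, Mosc. Math. J. \textbf{15} (2015), 1--29.

\bibitem[BR]{BR} A.~Bassa and C.~Ritzenthaler, \emph{Good recursive towers over prime fields exist}, Math. Ann. \textbf{378} (2020), 599--604.

\bibitem[DM]{DM} I.~Duursma and K.-H. Mak, \emph{On lower bounds for the Ihara constants $A(2)$ and $A(3)$}, Compos. Math. \textbf{149} (2013), 1108--1128.

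\bibitem[DV]{DV} V.~G. Drinfeld and S.~G. Vl\u adu\c t, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem[Er]{Er} M.~Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. \textbf{22} (2012), no.~5.

\bibitem[GS]{GS} A.~Garcia and H.~Stichtenoth, \emph{A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vl\u adu\c t bound}, Invent. Math. \textbf{121} (1995), 211--222.

\bibitem[HM]{HM} F.~Hajir and C.~Maire, \emph{Extensions of number fields with wild ramification of bounded depth}, Int. Math. Res. Not. (2002), 667--696.

\bibitem[Ih]{Ih} Y.~Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 721--724.

\bibitem[Kac]{Kac} V.~G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

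\bibitem[La]{La} K.~Lauter, \emph{Deligne--Lusztig curves as ray class fields}, Manuscripta Math. \textbf{98} (1999), 87--96.

\bibitem[Lz]{Lz} M.~Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. \textbf{71} (1954), 101--190.

\bibitem[Se]{Se} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[Zi]{Zi} T.~Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. 199, Springer, 1985, 503--511.

\end{thebibliography}

\end{document}
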